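\documentclass[12pt]{article}
\usepackage[round,authoryear]{natbib}
\usepackage{amsthm,amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\def\EE{\mathbb{E}}\def\PP{\mathbb{P}}\def\RR{\mathbb{R}}\def\CC{\mathbb{C}}
\def\calS{\mathcal{S}}\def\calE{\mathcal{E}}\def\calV{\mathcal{V}}\def\calG{\mathcal{G}}
\def\what{\widehat}\def\wtilde{\widetilde}\def\tran{\mathsf{T}}\def\subf{\mathsf{F}}

\begin{document}
\title{Tomography of Low-Rank Quantum States\\ from Pauli Measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many copies of an $n$-qubit state of rank $r$ are needed to learn it when every qubit is measured in one of the three Pauli bases. By alternating debiasing and low-rank projection, we show that $O(2^nr^{\log_25}/\varepsilon^4)$ copies suffice for trace distance $\varepsilon$. The measurements are nonadaptive and the computation is polynomial in $2^n$. The best bounds known to us for mixed states grow at least as $3^n$. We also show that $\Omega(2^nr^2/\varepsilon^4)$ copies are necessary for $r\ge3$ and $(r/2^n)^{1/50}\le\varepsilon\le c$, even with bases chosen adaptively from copy to copy. In this range the copy complexity for every fixed rank $r\ge3$ is therefore $\Theta(2^n/\varepsilon^4)$, so the rate $2^n/\varepsilon^2$ of pure states does not extend to mixed states. The exponent $\log_25$ is the smallest one that can hold for all ranks. The main tool is a hypercontractive inequality for an estimator that is debiased one qubit at a time.
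\end{abstract}

\section{Introduction}\label{sec:intro}
Quantum state tomography is the estimation of a density matrix $\rho\in\CC^{d\times d}$, $d=2^n$, from measurements on $N$ independent copies of an $n$-qubit system. Here $\rho\succeq0$, $\tr\rho=1$ and $\rank\rho\le r$. Let $P_0=I$, and let $P_1,P_2,P_3$ be the Pauli matrices. A {\it Pauli measurement} chooses a basis $b\in\{1,2,3\}^n$ and returns an outcome $o\in\{\pm1\}^n$ with probability
\begin{equation}\label{eq:model}
\PP(o\mid b)=\tr\Big(\rho\bigotimes_{j=1}^n\frac{I+o_jP_{b_j}}{2}\Big).
\end{equation}
It needs no entangling gate, which makes it the usual choice in experiments. A scheme is {\it adaptive} if the basis for a copy may depend on the outcomes from earlier copies. We measure accuracy by the trace distance $\frac12\|\what\rho-\rho\|_1$ or by the fidelity $F(\rho,\what\rho)=\|\rho^{1/2}\what\rho^{1/2}\|_1^2$. The two are related by
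\begin{equation}\label{eq:FvG}
1-\sqrt{F(\rho,\what\rho)}\le\tfrac12\|\what\rho-\rho\|_1\le\sqrt{1-F(\rho,\what\rho)}
\end{equation}
\citep{fuchs}. The {\it copy complexity} is the least $N$ for which some scheme attains trace distance $\varepsilon$, with probability at least $2/3$, for every state of rank at most $r$.

When entangled measurements are allowed, the cost is linear in $d$. Joint measurements of all copies need about $dr/\varepsilon^2$ of them \citep{odonnell,haah}. Measurements of one copy at a time in random global bases need $O(dr^2/\varepsilon^2)$ \citep{kueng}, and no nonadaptive single-copy scheme does better \citep{haah,lowe}.

Under (\ref{eq:model}) the known rates are exponentially larger. Compressed sensing with Pauli observables uses $O(4^nr^2n/\varepsilon^2)$ copies \citep{gross,flammia}. \cite{guta} kept the outcomes of all qubits and showed that projected least squares succeeds with
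\begin{equation}\label{eq:GKKT}
N=O\big(3^nr^2n/\varepsilon^2\big).
\end{equation}
Linear inversion has mean squared Frobenius error $O(5^n/N)$, which after rank truncation gives
\begin{equation}\label{eq:Yu}
N=O\big(5^nr/\varepsilon^2\big);
\end{equation}
see \cite{yu} and \cite{acharyaa} for the case $r=d$.

Two extreme cases have recently been resolved. At full rank, \cite{acharyab} proved that $\Omega(10^n/(\sqrt n\,\varepsilon^2))$ copies are necessary for small $\varepsilon$, which nearly matches (\ref{eq:Yu}). At rank one, \cite{grewal} showed that
\begin{equation}\label{eq:pure}
N=\wtilde O\big(2^n/\varepsilon^2\big)
\end{equation}
copies suffice, where $\wtilde O$ hides logarithmic factors. This leaves open whether mixed states of low rank can be learned at a cost linear in $d$, and whether (\ref{eq:pure}) extends to them with a factor depending on $r$. Already for $r=2$ we know of no bound that improves on the factor $3^n$ in (\ref{eq:GKKT}).

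This paper answers the first question positively and the second negatively. We construct a nonadaptive scheme that succeeds with
\begin{equation}\label{eq:upper}
N=O\big(2^nr^{\log_25}/\varepsilon^4\big),\qquad \log_25=2.32\ldots,
\end{equation}
for all $r$ and $\varepsilon$. We then prove that every adaptive scheme needs
\begin{equation}\label{eq:lower}
N=\Omega\big(2^nr^2/\varepsilon^4\big)
\end{equation}
when $r\ge3$ and $(r/d)^{1/50}\le\varepsilon\le c$. For $r=2$ the lower bound holds up to a factor $\log(1/\varepsilon)$.

These bounds have two main consequences. First, they determine the copy complexity of every fixed rank $r\geq 3$ up to a constant factor, over an exponentially wide range of $\varepsilon$. In particular, the exponent of $1/\varepsilon$ jumps from two to four between pure and mixed states. Second, at constant accuracy (\ref{eq:upper}) improves on both (\ref{eq:GKKT}) and (\ref{eq:Yu}) for every $r=o(d)$. It equals $2^n$ at $r=1$ and $10^n$ at $r=d$, so its exponent of $r$ cannot be lowered uniformly in $r$. For intermediate ranks a factor of at most $r^{0.33}$ separates (\ref{eq:upper}) from (\ref{eq:lower}), and we do not close this gap.

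Our method comes from noisy matrix completion. \cite{xiayuan} correct an initial estimate by inverse-probability-weighted residuals from an independent sample, and then project the result onto its leading singular spaces. The correction is unbiased whatever the initial estimate is, and the projection removes most of the variance. We use the correction inside each copy, one qubit at a time. We use the projection along a binary tree of conditional states. The tree is not ours: it was used for pure states by \cite{pereira} and \cite{grewal}, and the latter is the work closest to this one.

The main technical step concerns a subspace of dimension $R$ on $m$ qubits. We show that the compression of an arbitrary state to this subspace has an unbiased estimator with mean squared Frobenius norm at most $5^m(R/2^m)^{4/3}$. The proof is an induction on qubits, in the style of the quantum hypercontractive inequalities of \cite{montanaro} and \cite{king}. Those inequalities concern a fixed product map. Here the map applied to each qubit depends on the earlier outcomes, so a different induction step is needed.

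The paper is organized as follows. Section~\ref{sec:method} describes the estimator and Section~\ref{sec:theory} bounds its error. Section~\ref{sec:lower} gives the lower bound. Section~\ref{sec:init} states the hypercontractive inequality. The theorems are proved in Section~\ref{sec:proofs} and the lemmas in the Appendix.

\section{Estimating Low-Rank States}\label{sec:method}
We write $\|\cdot\|$, $\|\cdot\|_{\subf}$ and $\|\cdot\|_1$ for the operator, Frobenius and trace norms. The letters $c,C$ denote positive absolute constants that may change from line to line.

Let $\calS=\{1,2,3\}\times\{\pm1\}$. Measuring $m$ qubits in independent uniformly random bases returns $s=((b_j,o_j))_{j\le m}\in\calS^m$. For a state $\omega$, the probability of $s$ is $\tr(E_s\omega)$, where
$$
E_s=\bigotimes_{j=1}^m\frac{I+o_jP_{b_j}}{6}.
$$
Let $Q$ be an orthogonal projector on $m$ qubits. A map $f$ from $\calS^m$ to Hermitian matrices is {\it unbiased on $Q$} if $f(s)=Qf(s)Q$ for all $s$ and
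\begin{equation}\label{eq:unbiased}
\sum_s\tr(E_sX)f(s)=QXQ\qquad\text{for all matrices }X.
\end{equation}
Its largest second moment over all states is
\begin{equation}\label{eq:v}
v(f)=\Big\|\sum_s\|f(s)\|_{\subf}^2E_s\Big\|.
\end{equation}
Let $v(Q)$ be the infimum of $v(f)$ over the maps unbiased on $Q$. Let $f_Q$ be such a map with $v(f_Q)\le2v(Q)$.

For $x\in\{0,1\}^{n-m}$ define the block
$$
\rho_x=(\langle x|\otimes I)\,\rho\,(|x\rangle\otimes I).
$$
It acts on the last $m$ qubits, is positive semidefinite and has rank at most $r$. The traces of the blocks at a given level $m$ sum to one. Put
$$
k=\lceil\log_2r\rceil,\qquad\kappa=5/2^{7/3}<1,\qquad N_m=\lceil N_*\kappa^{(m-k)/3}\rceil,
$$
where $N_*\ge1$ is a parameter. For $m=k,\ldots,n$ in turn, the procedure performs the following steps.

\begin{itemize}
\item {\it Step 1 (Sampling)}: On $N_m$ fresh copies, measure the first $n-m$ qubits in the computational basis and the others in uniformly random Pauli bases. Record the results as $(x_i,s_i)$, $i\le N_m$.
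\item {\it Step 2 (Initialization)}: For each $x\in\{0,1\}^{n-m}$, set $Q_x=I$ if $m=k$, and otherwise set
$$
Q_x=|0\rangle\langle0|\otimes\Pi_{x0}+|1\rangle\langle1|\otimes\Pi_{x1}.
$$
\item {\it Step 3 (Debiasing)}: Compute $\what B_x=N_m^{-1}\sum_{i:x_i=x}f_{Q_x}(s_i)$.
\item {\it Step 4 (Projection)}: Regard $\what B_x$ as an operator on the range of $Q_x$. Let $\Pi_x$ project onto the eigenvectors of its $r$ largest eigenvalues.
\end{itemize}

At level $n$ there is a single block, indexed by the empty string. Form $\wtilde B$ from $\what B_\emptyset$ by keeping the positive parts of its $r$ largest eigenvalues and setting the others to zero. The output is $\what\rho=\wtilde B/\tr\wtilde B$, or any pure state if $\wtilde B=0$.

\paragraph{Initialization.}
The support of $\rho_x$ lies in the direct sum of the supports of its two diagonal blocks $\rho_{x0}$ and $\rho_{x1}$. So $Q_x$ is a natural guess for a space containing it. Its rank is between $r$ and $2r$. The guess enters only the data analysis, and all measurement settings can be drawn in advance.

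\paragraph{Debiasing.}
The projector $Q_x$ is computed from lower levels and is independent of the current sample. By (\ref{eq:unbiased}), $\what B_x$ is conditionally unbiased for $Q_x\rho_xQ_x$, however inaccurate $Q_x$ may be. Minimizing (\ref{eq:v}) under (\ref{eq:unbiased}) is a semidefinite program of size polynomial in $6^m$. There are fewer than $2d$ such programs, so the running time is polynomial in $d$ and $N_*$.

\paragraph{Spectral Projection.}
Step 2 doubles the dimension and Step 4 halves it again. We never need $\Pi_x$ to be close to an eigenspace of $\rho_x$. We only track how much of the trace of $\rho$ has been discarded. These losses add up over the tree, and no eigengap is involved.

\section{Accuracy of $\what\rho$}\label{sec:theory}

\subsection{General results}
\begin{theorem}\label{thm:upper}
Let $1\le r\le d$ and let $\rho$ be any state of rank at most $r$. The procedure of Section~\ref{sec:method} uses at most $C(N_*+n)$ copies and returns a state of rank at most $r$ with
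$$
\EE\big[1-F(\rho,\what\rho)\big]\le C\sqrt{\frac{d\,r^{\log_25}}{N_*}}.
$$
\end{theorem}

By Markov's inequality, $O(dr^{\log_25}/\gamma^2)$ copies give fidelity at least $1-\gamma$ with probability $2/3$, for any $\gamma\in(0,1)$. Taking $\gamma=\varepsilon^2$ in (\ref{eq:FvG}) yields (\ref{eq:upper}). Nothing is assumed about the eigenvalues or eigenvectors of $\rho$. The constant $C$ is large because $\kappa$ is close to one.

\subsection{Specific examples}
\paragraph{Example 1:} For bounded rank, $O(2^n/\varepsilon^4)$ copies suffice. At constant accuracy this is the order of the number of parameters, and it is smaller than (\ref{eq:GKKT}) by a factor $n(3/2)^n$. For $r=1$ it has no logarithmic factor, but (\ref{eq:pure}) has the better dependence on $\varepsilon$.

\paragraph{Example 2:} Let $r=d^\theta$ with $0<\theta<1$, and let $\varepsilon$ be constant. The exponent of $d$ in (\ref{eq:upper}) is $1+\theta\log_25$. The better of (\ref{eq:GKKT}) and (\ref{eq:Yu}) gives $\min\{\log_23+2\theta,\ \log_25+\theta\}$, which is strictly larger. At $\theta=1/2$ the two exponents are about $2.16$ and $2.58$.

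\paragraph{Example 3:} Let $r=d$, and let $\varepsilon$ be a small constant. Then (\ref{eq:upper}) is $O(10^n)$. By the lower bound $\Omega(10^n/\sqrt n)$ of \cite{acharyab}, no bound of the form $2^nr^a\,{\rm poly}(n)$ with $a<\log_25$ can hold for all ranks.

\section{Lower Bounds}\label{sec:lower}
Passing from fidelity to trace distance through (\ref{eq:FvG}) is often wasteful. For Pauli measurements of mixed states, the next result shows that it loses nothing in the exponent of $\varepsilon$.

\begin{theorem}\label{thm:lower}
There are absolute constants $c_0,c_1>0$ with the following property. Let $r\ge2$ and $(r/d)^{1/50}\le\varepsilon\le c_0$. Suppose that an adaptive Pauli scheme with $N$ copies attains trace distance $\varepsilon$, with probability at least $2/3$, for every state of rank at most $r$. Then
$$
N\ge c_1\frac{dr^2}{\varepsilon^4}\quad\text{if }r\ge3,\qquad\qquad
N\ge c_1\frac{d}{\varepsilon^4\log(1/\varepsilon)}\quad\text{if }r=2.
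$$
\end{theorem}

For fixed $r\ge3$ and $\varepsilon$ in this range, Theorems~\ref{thm:upper} and~\ref{thm:lower} show that the copy complexity is $\Theta(2^n/\varepsilon^4)$, with or without adaptivity. By (\ref{eq:FvG}), it is $\Theta(2^n/\gamma^2)$ for fidelity $1-\gamma$ when $\gamma=\varepsilon^2$. Some lower limit on $\varepsilon$ is necessary, since (\ref{eq:GKKT}) is smaller than (\ref{eq:lower}) once $\varepsilon^2\ll(2/3)^n/n$.

A quadratic penalty of this kind is known for {\it fidelity} under {\it nonadaptive} measurements \citep{haah,chen}. Theorem~\ref{thm:lower} concerns trace distance and allows adaptivity. The reason for it is as follows. Mix a product state with a state whose outcome distribution is spread out in every Pauli basis. Then rotate the product state by an angle $\varepsilon$ towards a random direction. The trace distance changes at first order. The first-order change in the outcome law, however, is an interference between two distributions with exponentially small overlap. Only the term of order $\varepsilon^2$ is visible, and the spread-out component acts as background noise for it. A pure state has no such component.

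\section{Initial Estimates for Single Qubits}\label{sec:init}
It remains to bound $v(Q)$. For $t\in\RR^3$ write $P_t=\sum_bt_bP_b$. Given an initial estimate $(I+P_t)/2$ of a qubit and one observation $(b,o)$, define the debiased estimate
\begin{equation}\label{eq:D}
D(b,o;t)=\frac{I+P_t}{2}+3\,(o-t_b)\,\frac{P_b}{2}.
\end{equation}
The factor $3$ is the inverse of the probability of the basis $b$. This is the correction of \cite{xiayuan}, written in the Pauli basis. It is unbiased for every $t$. On $m$ qubits we may therefore let the initial estimate for each qubit depend on the observations from the preceding ones.

Fix a reference state $\omega$ on $m$ qubits. Let $t^{(j)}=t^{(j)}(s_1,\ldots,s_{j-1})$ be the Bloch vector of qubit $j$, under $\omega$, conditional on the first $j-1$ observations. Thus $|t^{(j)}|\le1$ and
$$
\EE_\omega[o_j\mid s_1,\ldots,s_{j-1},b_j]=t^{(j)}_{b_j}.
$$
For histories of probability zero take $t^{(j)}=0$. Define
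$$
Y_m(s)=\bigotimes_{j=1}^mD(s_j;t^{(j)}).
$$
For a $q\times q$ matrix $A$, let $\|A\|_{(p)}=(q^{-1}\tr|A|^p)^{1/p}$ be the normalized Schatten norm.

\begin{theorem}\label{thm:hyper}
For every state $\omega$ on $m$ qubits, we have $\sum_s\tr(E_sX)Y_m(s)=X$ for all $X$, and
\begin{equation}\label{eq:hyper}
\EE_\omega\tr(AY_mAY_m)\le5^m\|A\|_{(3/2)}^2\qquad\text{for all }A\succeq0.
\end{equation}
Consequently, every projector $Q$ of rank $R$ satisfies $v(Q)\le5^m(R/2^m)^{4/3}$.
\end{theorem}

The last assertion follows from the minimax theorem, so the procedure does not need to know $\omega$. State-dependent unbiased reconstructions are known as optimal dual frames \citep{dariano,innocenti}. What is new here is the explicit bound, valid for every entangled state and every subspace.

The initial estimates are essential. Taking $t^{(j)}=0$ throughout gives the classical shadow of \cite{huang}, for which (\ref{eq:hyper}) fails already on one qubit. With $\omega=|0\rangle\langle0|$ and $A=I+xP_3$, the left side is then $5+2x-x^2$ and the right side is $5+O(x^2)$.

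\section{Proofs}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:hyper}}

\subsubsection{Preliminary bounds}
Let $A\succeq0$ act on $j$ qubits. Expand it in the last qubit as $A=\sum_{\alpha=0}^3A_\alpha\otimes P_\alpha$. Then each $A_\alpha$ is Hermitian and $A_0\succeq0$. For $w\in\RR^3$ put $A_w=\sum_{b=1}^3w_bA_b$. With $\calE$ the normalized partial trace over the last qubit, put
$$
A'=(\calE A^{3/2})^{2/3},\qquad\text{so that}\qquad\|A'\|_{(3/2)}=\|A\|_{(3/2)}.
$$
Fix a Hermitian matrix $Y$ on $j-1$ qubits, and write
$$
g(B)=\tr(BYBY),\qquad g_{\alpha\beta}=\tr(A_\alpha YA_\beta Y).
$$
The $4\times4$ matrix $(g_{\alpha\beta})$ is real and symmetric. For a real symmetric $4\times4$ matrix $S$ define
$$
\langle S,g\rangle=\sum_{\alpha,\beta}S_{\alpha\beta}g_{\alpha\beta},\qquad
\Sigma_S=\sum_{\alpha,\beta}S_{\alpha\beta}P_\alpha\otimes\overline{P_\beta}.
$$
For $t\in\RR^3$ with $|t|\le1$, write $u=|t|^2$ and $\Delta=\diag(t_1^2,t_2^2,t_3^2)$. We need three lemmas.

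\begin{lemma}\label{lem:convex}
For every orthonormal basis $w_1,w_2,w_3$ of $\RR^3$,
$$
\sum_{i=1}^3\|A_{w_i}\|_{(3/2)}^2\le\frac{12}{5}\Big(\|A\|_{(3/2)}^2-\|A_0\|_{(3/2)}^2\Big).
$$
\end{lemma}

\begin{lemma}\label{lem:holder}
For every real symmetric $S$, we have $\langle S,g\rangle\le\|(\Sigma_S)_+\|_{(3)}\,g(A')$, where $(\cdot)_+$ denotes the positive part.
\end{lemma}

\begin{lemma}\label{lem:four}
For $|t|\le1$ let
$$
L=\frac u3I+\frac13tt^{\tran}-2\Delta,\qquad
S(t)=\begin{pmatrix}5-2u&2t^{\tran}\\2t&2L\end{pmatrix}.
$$
Then $\|(\Sigma_{S(t)})_+\|_{(3)}\le5$.
\end{lemma}

\subsubsection{One step of the induction}
Let $b$ be uniform on $\{1,2,3\}$, let $\EE[o\mid b]=t_b$, and put $D=D(b,o;t)$. Then $D=(I+P_\zeta)/2$ with $\zeta=t+3(o-t_b)e_b$, and
$$
\EE\zeta=t,\qquad\EE\zeta\zeta^{\tran}=tt^{\tran}+3(I-\Delta),\qquad\EE|\zeta|^2=9-2u.
$$
The Pauli relations give, for $a,a'\in\{1,2,3\}$,
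$$
\tr D^2=\frac{1+|\zeta|^2}{2},\qquad\tr(P_aD^2)=\zeta_a,\qquad
\tr(P_aDP_{a'}D)=\frac{1-|\zeta|^2}{2}\delta_{aa'}+\zeta_a\zeta_{a'}.
$$
Hence $\EE\tr\big(A(Y\otimes D)A(Y\otimes D)\big)=\langle\Gamma,g\rangle$, where
\begin{equation}\label{eq:Gamma}
\Gamma=\begin{pmatrix}5-u&t^{\tran}\\t&(u-1)I+tt^{\tran}-3\Delta\end{pmatrix}
=\frac52\begin{pmatrix}1&0\\0&0\end{pmatrix}+\frac12S(t)+\begin{pmatrix}0&0\\0&J-I\end{pmatrix}
\end{equation}
and $J=\frac23(uI+tt^{\tran})-\Delta$.

Let $\calV$ consist of the nine unit vectors $e_a$ and $(e_a\pm e_{a'})/\sqrt2$ with $a<a'$. They form three orthonormal bases, each made of one $e_a$ and the two vectors of the second kind orthogonal to it. In particular $\sum_{w\in\calV}ww^{\tran}=3I$. We claim that
\begin{equation}\label{eq:J}
J=\sum_{w\in\calV}\nu_www^{\tran}\qquad\text{with }0\le\nu_w\le2/3.
\end{equation}
For each $a<a'$, give weight $\frac43|t_at_{a'}|\le\frac23$ to the vector $(e_a\pm e_{a'})/\sqrt2$ whose sign is that of $t_at_{a'}$, and weight zero to the other. This reproduces the off-diagonal entries of $J$. The weight left for $e_a$ is
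$$
\frac23u-\frac13t_a^2-\frac23|t_a|\sum_{a'\ne a}|t_{a'}|
=\frac23\sum_{a'\ne a}\Big(|t_{a'}|-\frac{|t_a|}{2}\Big)^2.
$$
The left side shows that it is at most $2/3$, and the right side that it is nonnegative. This proves (\ref{eq:J}).

It follows that $J-I=\sum_w(\nu_w-\frac13)ww^{\tran}$, with coefficients of absolute value at most $1/3$. If $B$ is Hermitian with eigenvalues $\lambda_i$, then $g(B)=\sum_{i,i'}\lambda_i\lambda_{i'}|Y_{ii'}|^2$ in its eigenbasis. So $|g(B)|\le g(|B|)$. Combining this with (\ref{eq:Gamma}) and Lemmas~\ref{lem:holder} and~\ref{lem:four}, we obtain
\begin{equation}\label{eq:step}
\EE\tr\big(A(Y\otimes D)A(Y\otimes D)\big)\le\frac52g(A_0)+\frac52g(A')+\frac13\sum_{w\in\calV}g(|A_w|).
\end{equation}
The eleven matrices $A_0$, $A'$ and $|A_w|$ are positive semidefinite. They depend on neither $t$ nor $Y$.

\subsubsection{Completion of the proof}
Let $Y_j$ be the product of the first $j$ factors of $Y_m$, with $Y_0=1$. We prove (\ref{eq:hyper}) for $Y_j$ by induction on $j$. The case $j=0$ is an equality. For the step, condition on $s_1,\ldots,s_{j-1}$ and apply (\ref{eq:step}) with $Y=Y_{j-1}$ and $t=t^{(j)}$. Take expectations and apply the induction hypothesis to each of the eleven matrices. Then use Lemma~\ref{lem:convex} for each of the three bases in $\calV$. This gives
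\begin{align*}
\EE_\omega\tr(AY_jAY_j)&\le5^{j-1}\Big[\frac52\|A_0\|_{(3/2)}^2+\frac52\|A\|_{(3/2)}^2+\frac{12}5\big(\|A\|_{(3/2)}^2-\|A_0\|_{(3/2)}^2\big)\Big]\\
&\le5^j\|A\|_{(3/2)}^2.
\end{align*}
The last step uses $\|A_0\|_{(3/2)}\le\|A\|_{(3/2)}$, which also follows from Lemma~\ref{lem:convex}.

Next we check unbiasedness. For $X=\frac12\sum_\alpha x_\alpha P_\alpha$ on one qubit and any $t$,
$$
\sum_{b,o}\frac{x_0+ox_b}{6}D(b,o;t)=x_0\frac{I+P_t}{2}+\frac12\sum_b(x_b-t_bx_0)P_b=X.
$$
For $X=X_1\otimes\cdots\otimes X_m$, apply this identity to the sum over $s_m$, then to the sum over $s_{m-1}$, and so on. The general case follows by linearity.

Finally, let $Q$ have rank $R$ and put $\Psi(f,\omega)=\sum_s\tr(E_s\omega)\|f(s)\|_{\subf}^2$. For each $\omega$, the map $f=QY_mQ$ is unbiased on $Q$. By (\ref{eq:hyper}) with $A=Q$, it satisfies $\Psi(f,\omega)\le5^m(R/2^m)^{4/3}$. The function $\Psi$ is continuous, convex in $f$ and affine in $\omega$. The unbiased maps form a convex set and the states form a compact convex set. The minimax theorem \citep{sion} therefore gives
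$$
v(Q)=\inf_f\max_\omega\Psi(f,\omega)=\sup_\omega\inf_f\Psi(f,\omega)\le5^m(R/2^m)^{4/3}.\eqno\qed
$$

\subsection{Proof of Theorem~\ref{thm:upper}}
The number of copies is $\sum_mN_m\le N_*/(1-\kappa^{1/3})+n+1$. Write
$$
B_x=Q_x\rho_xQ_x,\qquad Z_x=\what B_x-B_x,\qquad e=\sum_{m=k}^n\ \sum_{x\in\{0,1\}^{n-m}}\|Z_x\|_1.
$$
We first bound $\EE e$, and then show that $1-F(\rho,\what\rho)\le5e$.

At level $m$, a copy returns $(x,s)$ with probability $\tr(E_s\rho_x)$. Condition on the lower levels. Then $\what B_x$ is an average of $N_m$ independent matrices with mean $B_x$. Since $\rank Q_x\le2r$, Theorem~\ref{thm:hyper} gives
$$
\EE\|Z_x\|_{\subf}^2\le\frac{v(f_{Q_x})\tr\rho_x}{N_m}\le\frac{2\cdot5^m(2r/2^m)^{4/3}}{N_m}\tr\rho_x.
$$
Also $\|Z_x\|_1\le\sqrt{2r}\|Z_x\|_{\subf}$, and $\sum_x\sqrt{\tr\rho_x}\le2^{(n-m)/2}$ by the Cauchy--Schwarz inequality. Therefore
$$
\EE\sum_{x\in\{0,1\}^{n-m}}\|Z_x\|_1\le\Big(\frac{2^{10/3}\,d\,r^{7/3}\kappa^m}{N_m}\Big)^{1/2}
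\le\Big(\frac{2^{10/3}\,d\,r^{\log_25}}{N_*}\Big)^{1/2}\kappa^{(m-k)/3}.
$$
Here we used $\kappa^k\le r^{\log_2\kappa}=r^{\log_25-7/3}$. Summing over $m$,
\begin{equation}\label{eq:Ee}
\EE e\le C\sqrt{d\,r^{\log_25}/N_*}.
\end{equation}

Since $\rank B_x\le r\le\rank Q_x$, there is a projector $\Pi_x^\circ\preceq Q_x$ of rank $r$ whose range contains that of $B_x$. By the choice of $\Pi_x$, we have $\tr(\Pi_x\what B_x)\ge\tr(\Pi_x^\circ\what B_x)$. Hence
\begin{equation}\label{eq:loss}
\tr(Q_x\rho_x)-\tr(\Pi_x\rho_x)=\tr\big((\Pi_x^\circ-\Pi_x)B_x\big)\le\tr\big((\Pi_x-\Pi_x^\circ)Z_x\big)\le\|Z_x\|_1.
\end{equation}
At level $k$ we have $\sum_x\tr(Q_x\rho_x)=1$. At every higher level,
$$
\tr(Q_x\rho_x)=\tr(\Pi_{x0}\rho_{x0})+\tr(\Pi_{x1}\rho_{x1}).
$$
Summing (\ref{eq:loss}) over the levels below $n$ shows that $z=\tr(Q_\emptyset\rho)$ satisfies
$$
1-z\le e-\|Z_\emptyset\|_1.
$$

We may assume $e<1/5$. Then $\sigma=B_\emptyset/z$ is a state of rank at most $r$, and
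$$
\|\what B_\emptyset-\sigma\|_1\le\|Z_\emptyset\|_1+1-z\le e.
$$
By Mirsky's inequality, the $\ell_1$ distance between the ordered eigenvalues of $\what B_\emptyset$ and $\sigma$ is at most $e$. Since $\sigma\succeq0$ has rank at most $r$, this gives $\|\wtilde B-\what B_\emptyset\|_1\le e$. Thus $\|\wtilde B-\sigma\|_1\le2e$ and $|\tr\wtilde B-1|\le2e$, so that $\|\what\rho-\sigma\|_1\le4e$.

The state $\what\rho$ is supported on the range of $Q_\emptyset$, so $\what\rho^{1/2}\rho\what\rho^{1/2}=z\what\rho^{1/2}\sigma\what\rho^{1/2}$. By (\ref{eq:FvG}),
$$
F(\rho,\what\rho)=zF(\sigma,\what\rho)\ge(1-e)(1-2e)^2\ge1-5e.
$$
Together with (\ref{eq:Ee}), this proves the theorem.\qed

\subsection{Proof of Theorem~\ref{thm:lower}}
We apply Fano's inequality to a random family of states. As in \cite{lowe}, adaptivity is handled by a union bound over the available measurement settings.

Let $h=\min\{2,r-1\}$. Let $R$ be the largest power of two not exceeding $r-h$, so that $R\ge r/4$. Put $l=n-\log_2R$ and $a=10^5\varepsilon$. By taking $c_0$ small, we may assume that $a\le1/6$ and that $d/r\ge c_0^{-50}$ exceeds any given constant. The hypothesis on $\varepsilon$ implies
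\begin{equation}\label{eq:a}
a\ge2^{-l/50}\ge d^{-1/50}.
\end{equation}

Let $\psi\in\CC^2$ be a unit vector with Bloch vector $(1,1,1)/\sqrt3$, and let
$$
V_0=R^{-1/2}\,\psi^{\otimes l}\otimes I_R\in\CC^{d\times R}.
$$
Let $G\in\CC^{d\times R}$ and $H\in\CC^{d\times h}$ have independent circular complex Gaussian entries, of variance $1/(dR)$ and $1/d$ respectively. Define
$$
V=V_0+aG,\qquad T=\tr(VV^*+HH^*),\qquad\rho_G=(VV^*+HH^*)/T.
$$
This is a state of rank at most $r$. Let $\bar\rho$ be the state proportional to $V_0V_0^*+a^2I/d+HH^*$. It does not depend on $G$. Write $\PP_{\rho,b}$ for the law (\ref{eq:model}). Put $\Lambda=1$ if $h=2$, and $\Lambda=1+\log(1+a^{-2})$ if $h=1$.

\begin{lemma}\label{lem:KL}
With probability at least $0.9$, we have $\|G\|\le3/\sqrt R$, $\frac12\le\tr HH^*\le3$, and
\begin{equation}\label{eq:KL}
\max_b\ {\rm KL}(\PP_{\rho_G,b}\,\|\,\PP_{\bar\rho,b})\le12\Lambda a^4/R.
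\end{equation}
\end{lemma}

Fix a value of $H$ for which these conclusions hold on a set $\calG$ of matrices $G$ of probability at least $1/2$.

\begin{lemma}\label{lem:pack}
For every $G'\in\calG$,
$$
\PP\big(G\in\calG,\ \|\rho_G-\rho_{G'}\|_1\le4\varepsilon\big)\le e^{-dR/32}.
$$
\end{lemma}

Take a maximal subset of $\calG$ whose states are more than $4\varepsilon$ apart in trace norm. The balls of radius $4\varepsilon$ around its states cover $\{\rho_G:G\in\calG\}$. By Lemma~\ref{lem:pack}, the subset has at least $\frac12e^{dR/32}$ elements. Draw the unknown state uniformly from it. A scheme as in the theorem identifies this state with probability at least $2/3$. By Fano's inequality, the mutual information between the state and the transcript is at least $cdR$.

This mutual information is at most the average divergence between the law of the transcript under $\rho_G$ and its law under $\bar\rho$. The bound (\ref{eq:KL}) holds for every basis. By the chain rule, each such divergence is therefore at most $12N\Lambda a^4/R$, however the bases are chosen from past outcomes. We conclude that $N\ge cdR^2/(\Lambda a^4)$, which is the assertion.\qed

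\appendix

\section{Proof of Lemma~\ref{lem:convex}}
In this section all norms are $\|\cdot\|_{(3/2)}$. \cite{bcl} proved that, for $1\le p\le2$,
$$
\tfrac12\big(\|X+W\|_{(p)}^2+\|X-W\|_{(p)}^2\big)\ge\|X\|_{(p)}^2+(p-1)\|W\|_{(p)}^2.
$$
If $X+W$ and $X-W$ are unitarily conjugate, the case $p=3/2$ reads
\begin{equation}\label{eq:BCL}
\|X+W\|^2\ge\|X\|^2+\tfrac12\|W\|^2.
\end{equation}
Put $X_0=A_0\otimes I$ and $X_i=A_{w_i}\otimes P_{w_i}$. Then $A=X_0+X_1+X_2+X_3$, $\|X_0\|=\|A_0\|$ and $\|X_i\|=\|A_{w_i}\|$. Conjugation by $I\otimes P_{w_i}$ fixes $X_0$ and $X_i$ and changes the signs of the other two terms. Three applications of (\ref{eq:BCL}) give
$$
\|A\|^2\ge\|X_0+X_3\|^2+\tfrac12\|X_1+X_2\|^2\ge\|X_0\|^2+\tfrac12\|X_3\|^2+\tfrac12\|X_1\|^2+\tfrac14\|X_2\|^2.
$$
Averaging over the cyclic permutations of $1,2,3$ gives each $\|X_i\|^2$, $i\geq1$, the coefficient $5/12$.\qed

\section{Proof of Lemma~\ref{lem:holder}}
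The argument is an operator form of H\"older's inequality, of the kind underlying the vector-valued Schatten norms of \cite{pisier}.

Let $\Omega=A\otimes\overline A\succeq0$, with the tensor factors reordered so that the two distinguished qubits come last. Let $\calE_2$ be the normalized partial trace over these two qubits. Then
\begin{equation}\label{eq:Omega}
\calE_2[\Omega(I\otimes\Sigma_S)]=\sum_{\alpha,\beta}S_{\alpha\beta}A_\alpha\otimes\overline{A_\beta},\qquad
(\calE_2\Omega^{3/2})^{2/3}=A'\otimes\overline{A'}.
\end{equation}
Let $\lambda_i$ be the positive eigenvalues of $\Sigma_S$, with orthonormal eigenvectors $\phi_i$. For a matrix $X$ write $X_{[i]}=(I\otimes\phi_i)^*X(I\otimes\phi_i)$. Since $\Omega\succeq0$,
$$
\calE_2[\Omega(I\otimes\Sigma_S)]\preceq\frac14\sum_i\lambda_i\Omega_{[i]}.
$$
If there is no positive eigenvalue, the right side is zero. Otherwise we may rescale $S$ so that $\|(\Sigma_S)_+\|_{(3)}^3=\frac14\sum_i\lambda_i^3=1$. The map $(X_i)_i\mapsto\frac14\sum_i\lambda_i^3(X_i)_{[i]}$ is then positive and unital.

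For a positive unital map $\Phi$, an operator concave function $\varphi$ on $[0,\infty)$ and $X\succeq0$, Jensen's inequality states that $\Phi(\varphi(X))\preceq\varphi(\Phi(X))$ \citep{choi}. The function $x^{2/3}$ is operator concave and operator monotone. Taking $X_i=\lambda_i^{-3}\Omega^{3/2}$, we get
$$
\frac14\sum_i\lambda_i\Omega_{[i]}\preceq\Big(\frac14\sum_i(\Omega^{3/2})_{[i]}\Big)^{2/3}\preceq(\calE_2\Omega^{3/2})^{2/3}.
$$
By (\ref{eq:Omega}), in both cases,
$$
\sum_{\alpha,\beta}S_{\alpha\beta}A_\alpha\otimes\overline{A_\beta}\preceq\|(\Sigma_S)_+\|_{(3)}\,A'\otimes\overline{A'}.
$$
Evaluate both sides at the vector $y=\sum_{i,i'}Y_{ii'}\,e_i\otimes e_{i'}$. For Hermitian $B_1,B_2$ we have $y^*(B_1\otimes\overline{B_2})y=\tr(B_1YB_2Y)$, and the lemma follows.\qed

\section{Proof of Lemma~\ref{lem:four}}
The case $t=0$ is immediate, so let $u>0$. The matrix $\Sigma_{S(t)}$ represents the map $X\mapsto\sum_{\alpha,\beta}S(t)_{\alpha\beta}P_\alpha XP_\beta$ on $2\times2$ matrices. We use the identities
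$$
P_tP_a+P_aP_t=2t_aI,\qquad\sum_{b,b'}L_{bb'}P_bP_{b'}=(\tr L)I,\qquad
\sum_{b,b'}L_{bb'}P_bP_aP_{b'}=2P_{Le_a}-(\tr L)P_a,
$$
together with $\tr L=-\frac23u$. In the orthonormal basis $P_\alpha/\sqrt2$, the map has the matrix $5I+W$, where
$$
W=\begin{pmatrix}-\frac{10}3u&4t^{\tran}\\4t&K\end{pmatrix},\qquad K=\frac23uI+\frac43tt^{\tran}-8\Delta.
$$
We must show that $\frac14\tr(5I+W)_+^3\le125$.

\paragraph{The range of the spectrum.}
The matrix $3\Delta-tt^{\tran}$ is positive semidefinite by the Cauchy--Schwarz inequality, and its trace is $2u$. Writing $K=\frac23uI-\frac43(3\Delta-tt^{\tran})-4\Delta$ and using $\frac13tt^{\tran}\preceq\Delta\preceq uI$, we get
$$
-6uI\preceq K\preceq\frac23uI-\frac43tt^{\tran}.
$$
Substitute either bound for $K$ in $W$. The result splits into a $2\times2$ block, on the span of $(1,0)$ and $(0,t)$, and a scalar block. With $\delta=(16u+\frac{16}9u^2)^{1/2}\le4\sqrt u+\frac29$, we find
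$$
\lambda_{\max}(W)\le\max\Big\{\frac23u,\ \delta-2u\Big\}\le\frac{20}9,\qquad
\lambda_{\min}(W)\ge\min\Big\{-6u,\ -\frac{14}3u-\delta\Big\}\ge-9.
$$

\paragraph{A cubic majorant.}
On $[-9,2.25]$ we have
\begin{equation}\label{eq:major}
(5+y)_+^3\le(5+y)^3+0.08\,y^2(2.25-y)=125+75y+15.18y^2+0.92y^3.
\end{equation}
This is clear for $y\ge-5$. For $-9\le y\le-5$ it follows from
$$
|5+y|^3\le(4/9)^3|y|^3\le0.1|y|^3\le0.08\,y^2(2.25-y).
$$

\paragraph{Moments.}
Put $x_a=t_a^2/u$, $q=\sum_ax_a^2\in[1/3,1]$ and $q_3=\sum_ax_a^3$. Direct expansion gives
\begin{gather*}
\tr K=-\frac{14}3u,\qquad t^{\tran}Kt=(2-8q)u^2,\\
\tr K^2=\Big(-\frac{52}9+\frac{128}3q\Big)u^2,\qquad\tr K^3=\Big(-\frac{56}{27}+\frac{128}3q-256q_3\Big)u^3.
\end{gather*}
Since $\sum_ax_a=1$, Newton's identity gives $q_3=\frac12(3q-1)+3x_1x_2x_3\ge\frac12(3q-1)$. Hence
\begin{align*}
\tfrac14\tr W&=-2u,\\
\tfrac14\tr W^2&=\tfrac14\Big(\frac{100}9u^2+32u+\tr K^2\Big)=8u+\Big(\frac43+\frac{32}3q\Big)u^2,\\
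\tfrac14\tr W^3&=\tfrac14\Big(-\frac{1000}{27}u^3-160u^2+48\,t^{\tran}Kt+\tr K^3\Big)
\le-(16+96q)u^2+\Big(\frac{200}9-\frac{256}3q\Big)u^3.
\end{align*}
Inserting these in (\ref{eq:major}),
$$
\tfrac14\tr(5I+W)_+^3-125\le u\Big[-28.56+(5.52+73.6q)u+0.92\Big(\frac{200}9-\frac{256}3q\Big)u^2\Big].
$$
The bracket is affine in $q$, so it suffices to check the endpoints. At $q=1$ it is at most $-28+80u-58u^2$, which is negative because its discriminant is $6400-6496<0$. At $q=1/3$ it is at most $-28+31u-5u^2\le-2$ on $[0,1]$.\qed

\section{Proof of Lemma~\ref{lem:KL}}
The bounds on $\|G\|$ and $\tr HH^*$ hold with probability tending to one as $d\to\infty$. This follows from the standard bound on the norm of a Gaussian matrix and from Chebyshev's inequality.

Fix a basis $b$, with orthonormal vectors $\phi_o$. Put
$$
\pi_o=\|V_0^*\phi_o\|^2=\frac1R\prod_{j\le l}\frac{1+o_j/\sqrt3}{2}.
$$
Then $\sum_o\pi_o=1$. With $\beta=\frac12\big(\sqrt{1+1/\sqrt3}+\sqrt{1-1/\sqrt3}\big)<0.954<2^{-3/50}$, (\ref{eq:a}) gives
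\begin{equation}\label{eq:overlap}
\sum_o\sqrt{\pi_o/d}=\beta^l\le a^3.
\end{equation}
Define
$$
\xi_o=\sqrt{2dR/\pi_o}\ {\rm Re}\langle V_0^*\phi_o,G^*\phi_o\rangle,\qquad
\eta_o=\sqrt R\,\big(d\|G^*\phi_o\|^2-1\big),\qquad\chi_o=d\|H^*\phi_o\|^2.
$$
These triples are independent across $o$. Each $\xi_o$ is standard normal. Each $\eta_o$ is a standardized Gamma variable of shape $R$, so $\EE\eta_o^2=1$ and $\EE\eta_o^8\le C$. Each $\chi_o$ is a Gamma variable of shape $h$, independent of $G$, and $\EE(a^2+\chi_o)^{-1}\le\Lambda$.

The laws $\PP_{\rho_G,b}$ and $\PP_{\bar\rho,b}$ are proportional to
$$
p_o=\|V^*\phi_o\|^2+\chi_o/d\qquad\text{and}\qquad\bar p_o=\pi_o+(a^2+\chi_o)/d,
$$
and
$$
p_o-\bar p_o=a\sqrt{\frac{2\pi_o}{dR}}\,\xi_o+\frac{a^2}{d\sqrt R}\,\eta_o.
$$
Use $\bar p_o\ge2a\sqrt{\pi_o/d}$ for the first term and $\bar p_o\ge(a^2+\chi_o)/d$ for the second. This gives
\begin{equation}\label{eq:Ub}
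\sum_o\frac{(p_o-\bar p_o)^2}{\bar p_o}\le\frac{2a^4}{R}U_b,\qquad
U_b=\sum_o\Big[\frac{\sqrt{\pi_o/d}}{a^3}\,\xi_o^2+\frac{\eta_o^2}{d(a^2+\chi_o)}\Big].
\end{equation}
By (\ref{eq:overlap}), $\EE U_b\le1+\Lambda$. The summands of $U_b$ are independent, and the one indexed by $o$ has $L_4$ norm at most $Ca^{-3}(\sqrt{\pi_o/d}+1/d)$. The squares of these norms sum to at most $Ca^{-6}/d$. For independent centered variables, $\EE(\sum_iX_i)^4\le3(\sum_i\|X_i\|_{L_4}^2)^2$. Hence, by (\ref{eq:a}),
$$
\PP(U_b>2+\Lambda)\le Ca^{-12}d^{-2}\le Cd^{-1.76}.
$$
There are $3^n\le d^{1.59}$ bases. So with probability at least $1-Cd^{-0.17}$, we have $U_b\le3\Lambda$ for all of them.

Finally, let $\bar T=\sum_o\bar p_o$ and recall that $T=\sum_op_o$. Since $T\log(T/\bar T)-T+\bar T\ge0$,
$$
T\cdot{\rm KL}(\PP_{\rho_G,b}\,\|\,\PP_{\bar\rho,b})\le\sum_o\Big(p_o\log\frac{p_o}{\bar p_o}-p_o+\bar p_o\Big)\le\sum_o\frac{(p_o-\bar p_o)^2}{\bar p_o}.
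$$
As $T\ge\tr HH^*\ge1/2$, (\ref{eq:KL}) follows from (\ref{eq:Ub}).\qed

\section{Proof of Lemma~\ref{lem:pack}}
Let $\Pi$ project onto the orthogonal complement of the columns of $V_0$ and $H$. Its rank is at least $d-r\ge d/2$. Define
$$
K_G=I+aR\,G^*V_0,\qquad M_G=\frac Ra\,\Pi\rho_GV_0=\frac1T\,\Pi GK_G.
$$
For $G\in\calG$ we have $\|K_G-I\|\le3a\le1/2$ and $1/2\le T\le6$. Thus $\|M_G\|\le9/\sqrt R$.

Suppose that $G\in\calG$ and $\|\rho_G-\rho_{G'}\|_1\le4\varepsilon$. Since $\|V_0\|=R^{-1/2}$, we have $\|M_G-M_{G'}\|_1\le4\varepsilon\sqrt R/a$. Therefore
$$
\|M_G-M_{G'}\|_{\subf}^2\le\|M_G-M_{G'}\|\,\|M_G-M_{G'}\|_1\le72\varepsilon/a,
$$
and, because $\|K_G^{-1}\|\le2$ and $a=10^5\varepsilon$,
$$
\|\Pi G-TM_{G'}K_G^{-1}\|_{\subf}^2\le144\cdot72\,\varepsilon/a\le1/8.
$$
So $\Pi G$ lies within squared distance $1/8$ of a real line through the origin that is determined by $G'$ and $K_G$.

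The matrix $K_G$ depends only on $V_0^*G$, which is independent of $\Pi G$. The matrix $\Pi G$ is an isotropic Gaussian vector in a real space of dimension $D_*=2R\rank\Pi\ge dR$, with coordinate variance $1/(2dR)$. Given $K_G$, its squared distance to the line is distributed as $\chi^2_{D_*-1}/(2dR)$. Since $\PP(\chi^2_j\le j/2)\le e^{-j/16}$, the probability in the lemma is at most
$$
\PP\big(\chi^2_{D_*-1}\le dR/4\big)\le e^{-(D_*-1)/16}\le e^{-dR/32}.\eqno\qed
$$

\end{document}
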